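\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{corol}[theor]{Corollary}
\newtheorem{prop}[theor]{Proposition}
\newcommand{\re}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Two-weight norm inequalities for fractional operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-weight $T1$ theorem, for arbitrary Radon measures, for fractional and imaginary powers of elliptic operators with measurable coefficients and related multipliers. The theorem holds for every real operator in dimensions one and two, and fails for some real symmetric operator in each dimension $n\ge3$. In all dimensions it holds for complex coefficients that are small in BMO, or continuous and periodic. The positive results use no energy or pivotal condition. The counterexample comes from the failure of unique continuation.
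\end{abstract}
\maketitle

\section{Introduction}

After Muckenhoupt and Wheeden \cite{MW} had characterized the one-weight inequalities for $I_\alpha=(-\Delta)^{-\alpha/2}$, Sawyer solved the problem for two unrelated measures. In $L^2$ his answer reads as follows.

\begin{theor}[\cite{Saw}]
Let $0<\alpha<n$ and let $\sigma,\omega$ be Radon measures on $\re^n$. The map $f\mapsto I_\alpha(f\sigma)$ is bounded from $L^2(\sigma)$ to $L^2(\omega)$ if and only if it and its adjoint are uniformly bounded on indicators of cubes.
\end{theor}

For kernels with cancellation, Nazarov, Treil and Volberg asked whether such testing conditions, together with a Muckenhoupt condition, still suffice (see \cite{NTV}). This was proved for the Hilbert transform in \cite{LSSU, La, Hyt}, and very recently for the classical Riesz transforms by Li, Shen, Volberg and Wick \cite{LSVW}. The latter proof uses Taylor expansions of order $n$, the geometry of semialgebraic sets and the particular form of the Riesz kernel. For merely H\"older continuous kernels the theorem is known under an additional pivotal condition \cite{DLS}.

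Let now $L=-\dv(A\nabla)$, where $A$ is an elliptic matrix with bounded measurable complex entries. Auscher and Martell \cite{AM} obtained one-weight inequalities for $L^{-\alpha/2}$, and sufficient two-weight conditions appear in \cite{YY}. We ask whether the testing theorem is true for functions of $L$. Let $p_t(x,y)$ be the kernel of $e^{-tL}$, which has Gaussian bounds in all the cases below. For $0\le\alpha<n$ and a measurable function $m$ with $|m|\le1$, set
\begin{equation}\label{K}
K(x,y)=\int_0^\infty m(t)\,t^{\alpha/2}\,p_t(x,y)\,\frac{dt}t,\qquad x\ne y .
\end{equation}
Up to constants, $m=1$ gives $L^{-\alpha/2}$ for $\alpha>0$, and $m(t)=t^{i\gamma}$ gives $L^{-\alpha/2-i\gamma}$. In general $K$ is neither positive nor Lipschitz. Write $s=n-\alpha$ and
$$
T_{a,b}f(x)=\int_{a<|x-y|\le b}K(x,y)f(y)\,d\sigma(y).
$$
Let $\fN$ be the supremum over $0<a<b<\infty$ of the norms of $T_{a,b}:L^2(\sigma)\to L^2(\omega)$. With $B$ ranging over balls, put
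$$
\fA=\sup_B\frac{\sigma(B)^{1/2}\omega(B)^{1/2}}{r(B)^{s}},\qquad
\fT=\sup_{a,b,B}\frac{\|1_BT_{a,b}1_B\|_{L^2(\omega)}}{\sigma(B)^{1/2}},
$$
and let $\fT^*$ be the corresponding constant for the adjoints. Clearly $\fT,\fT^*\le\fN$. Our first main result is the converse.

\begin{theor}\label{main}
Assume one of the following:
\begin{enumerate}
\item[$(a)$] $n=1$;
\item[$(b)$] $n=2$ and $A$ is real;
\item[$(c)$] $\|A\|_{\rm BMO}$ is small enough, in terms of $n$ and ellipticity;
\item[$(d)$] $A$ is continuous and periodic.
\end{enumerate}
Then, for $0\le\alpha<n$, all $|m|\le1$ and all Radon measures $\sigma,\omega$,
\begin{equation}\label{T1}
\fN\le C\,(\fA+\fT+\fT^*),\qquad C=C(A,\alpha).
\end{equation}
\end{theor}

When the kernel does not vanish, the Muckenhoupt condition is necessary too.

\begin{corol}\label{cor}
Let $z\ne0$, $0\le\alpha={\rm Re}\,z<n$, and let $\|A\|_{\rm BMO}$ be small in terms of $n$, $z$ and ellipticity. For $L^{-z/2}$ and measures without common atoms, $\fN\approx\fA+\fT+\fT^*$.
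\end{corol}

Real operators have Gaussian bounds in every dimension, so one might expect the dimension to be irrelevant in $(b)$. Our second main result shows that it is not.

\begin{theor}\label{counter}
Let $n\ge3$, $0\le\alpha<n-1$ and $m(t)=\cos(\log t)$. There are a real symmetric elliptic matrix $A$ and Radon measures $\sigma,\omega$ such that $\fA+\fT+\fT^*<\infty$ and $\fN=\infty$. The two testing conditions even hold for the kernel $|K|$ and for indicators of all Borel sets.
\end{theor}

The operator here is a linear combination of $L^{-\alpha/2\pm i}$. Thus \emph{the two-weight $T1$ theorem holds for all real elliptic operators if and only if $n\le2$}. We do not treat exponents other than $2$, general complex coefficients in the plane, or operators without Gaussian bounds.

Theorem \ref{main} rests on a general statement, Theorem \ref{general}, about kernels that are well approximated by a finite dimensional space of rough functions. Three ingredients of its proof are shared with \cite{LSVW}: higher order cancellation, the embedding theorem of Culiuc and Treil \cite{CT}, and the comparison of the mass of a cube with that of its ancestors. In place of semialgebraic geometry we use an induction on the dimension of the approximating space, which needs only a doubling property of its elements. In Section \ref{sec:ell} we build such spaces from solutions of $L^Nh=0$. Doubling is a form of unique continuation, and in Section \ref{sec:counter} we prove Theorem \ref{counter} from a solution that vanishes on an open set.

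\section{Two-weight estimates for general operators}

\subsection{The general statement}

Fix $s,\delta>0$. A kernel is \emph{standard} if it and its transpose satisfy
$$
|K(x,y)|\lesssim|x-y|^{-s},\qquad |K(x,y)-K(x',y)|\lesssim\frac{|x-x'|^\delta}{|x-y|^{s+\delta}}\quad\text{if }2|x-x'|\le|x-y|.
$$
It is of \emph{finite type} on an interval $I\subset(0,\infty)$ if there are $\kappa>s$ and $C$ with the following property. For each ball $E$ of radius $b\in I$ there is a space $\PP$ of bounded functions on $3E$, containing the constants and of dimension at most $C$, such that for $x,y\in E$, $r\in I$, $r\le b$ and $B=B(x,r)$,
\begin{gather}
\sup_{2B}|h|\le C\sup_B|h|,\qquad |h(x')-h(x)|\le C\Big(\frac{|x'-x|}r\Big)^\delta\sup_B|h|\quad(h\in\PP,\ x'\in B),\label{FT1}\\
\inf_{h\in\PP}\sup_B|K(\cdot,y)-h|\le C\,r^\kappa|x-y|^{-s-\kappa}\qquad\text{if }2r\le|x-y|.\label{FT2}
\end{gather}

\begin{theor}\label{general}
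Let $K$ be standard. If $K$ and its transpose are of finite type on $(0,r_0]$ and on $[r_1,\infty)$ for some $r_0,r_1>0$, then \eqref{T1} holds for all Radon measures.
\end{theor}

We fix $\ep=\frac12\min(\delta,s,1)$ and an integer $J\ge0$. No constant will depend on $J$ or on the measures.

\subsection{The technical results}

Let $\D_k$ be the set of dyadic cubes of side $2^{-k}$ in $[-4,4)^n$ and $\D=\bigcup_{0\le k\le J}\D_k$. A cube $Q$ has center $x_Q$, level $k=k(Q)$ and ancestors $Q_j\in\D_j$. We also use the $3^n$ shifted dyadic grids $\D^\nu$. Any cube of side at most $2^{-i}/3$ lies in a cube of side $2^{-i}$ from one of them. A \emph{bump of level $k$} is a function with $0\le\psi\lesssim1$ and $|\nabla\psi|\lesssim2^k$.

By a \emph{space} we mean a finite measure space $(Z,\mu)$ whose points have a position $x_z\in[-4,4]^n$ and a level $k(z)\in\{0,\dots,J\}$, together with a subspace $\V\subset L^2(\mu)$ of bounded dimension. Sets and functions on $\re^n$ are pulled back to $Z$ by the position. Put
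$$
Z_k=\{z:k(z)\ge k\},\qquad \V_k=\{u\in L^2(\mu):u\text{ agrees on }Z_k\text{ with an element of }\V\}.
$$
The $\V_k$ increase and $\V_{J+1}=L^2(\mu)$. A measure on $[-4,4]^n$ is a space, with $k(z)\equiv J$ and $\V$ the constants.

Let $P_i^\nu$ be the orthogonal projection onto the functions that agree with an element of $\V_i$ on each cube of $\D^\nu$ of side $2^{-i}$. Define
$$
|u|_k=\|u\|+\sup_{\nu,\ i\ge k}2^{\ep(i-k)}\|u-P^\nu_iu\|.
$$
If $\psi$ is a bump of level $k$ and $c$ is its infimum on a cube of side $2^{-i}$, then $0\le\psi-c\lesssim\min(\psi,2^{k-i})$ there. Hence
\begin{equation}\label{bump}
|\psi u|_k\lesssim|u|_k,\qquad |\psi v|_k^2\lesssim\int\psi|v|^2\,d\mu\quad(v\in\V_{k+1}).
\end{equation}

The following coefficients are variants of the Lipschitz oscillation coefficients used in \cite{JNRT}. For $Q\in\D_k$ let
$$
\langle u\rangle_{\Lambda,Q}=\sup\{|\langle u,v\rangle|:\ v=0\text{ off }\Lambda Q,\ |v|_k\le1\},\qquad
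\beta_Q(u)=\inf_{v\in\V_k}\langle u-v\rangle_{4,Q},
$$
and $\beta^k(u)^2=\sum_{Q\in\D_k}\beta_Q(u)^2$. Given a large $\Lambda$, choose a shifted cube $S_Q\supset\Lambda Q$ of side $2^{k_0-k}$, where $k_0=k_0(\Lambda)$. Let $u_Q\in\V_{k-k_0}$ be a best approximation of $u$ in $L^2(S_Q,\mu)$, and set $\gamma_Q(u)=\langle u-u_Q\rangle_{\Lambda,Q}$. Thus $\beta_Q\le\gamma_Q$. In each argument $\Lambda$ is chosen after the other dilation constants, and estimates may depend on it.

\begin{lemma}\label{osc}
$(i)$ $\sum_Q\gamma_Q(u)^2\lesssim\|u\|^2$ and $\sum_{Q\subset P}\beta_Q(u)^2\lesssim\|1_{4P}u\|^2$.

$(ii)$ $\beta^k(u)\lesssim2^{-\ep(k-j)}|u|_j$ for $k\ge j$.

$(iii)$ There are self-adjoint contractions $S_0,\dots,S_{J+1}=I$ and operators $D_Q$ with
$$
S_{k+1}-S_k=\sum_{Q\in\D_k}D_Q,\qquad|\langle D_Qu,v\rangle|\lesssim\beta_Q(u)\,\beta_Q(v).
$$
For $Q\in\D_k$ and $i\in\{k,k+1\}$, the function $S_iu-u_Q$ equals on $CQ$ a sum of boundedly many terms $\psi v$, where $\psi$ is a bump of level $k$, $v\in\V_{k+1}$ and $\int\psi|v|^2\,d\mu\lesssim\gamma_Q(u)^2$.
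\end{lemma}

\begin{proof}
Expanding $u-u_Q$ on $S_Q\in\D^\nu$ gives
$$
\gamma_Q(u)\lesssim\sum_{i\ge k-k_0}2^{-\ep(i-k)}\|1_{S_Q}(P_{i+1}^\nu-P_i^\nu)u\|,
$$
and $(i)$ follows by orthogonality. Next, $\beta_Q(u)\le\|1_{4Q}(u-P^\nu_{k-4}u)\|$ for some $\nu$, which gives $(ii)$.

For a bump $\psi$ let $u^{\psi,i}\in\V_i$ be a best approximation of $u$ in $L^2(\psi\mu)$. Take bumps $\chi_Q$ supported in $2Q$ with $\sum_{\D_k}\chi_Q=1$ on $[-4,4]^n$. Write $u^Q=u^{\chi_Q,k}$ and $S_ku=\sum_{\D_k}\chi_Qu^Q$, so that $\langle S_ku,v\rangle=\sum\int\chi_Qu^Q\overline{v^Q}\,d\mu$. For $Q\in\D_k$ and $R\in\D_{k+1}$ put $u^{QR}=u^{\chi_Q\chi_R,k+1}$. By orthogonality, $\langle(S_{k+1}-S_k)u,v\rangle$ equals
$$
\sum_{Q}\sum_R\int\chi_Q\chi_R\Big[(u^{QR}-u^Q)\overline{(v^{QR}-v^Q)}-(u^{QR}-u^R)\overline{(v^{QR}-v^R)}\Big]d\mu.
$$
The inner sum defines $\langle D_Qu,v\rangle$. It is unchanged when elements of $\V_k$ are subtracted from $u$ and $v$. By \eqref{bump} and duality, $\|u^{\psi,i}\|_{L^2(\psi\mu)}\lesssim\langle u\rangle_{\Lambda,Q}$ if $i\le k+1$ and $\psi$ is a bump of level $k$ supported in $\Lambda Q$. With $\Lambda=4$ this bounds $D_Q$. Applied to $u-u_Q$, it gives the last assertion.
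\end{proof}

We recall the theorem of \cite{CT}. Let $W$ be a $d\times d$ positive matrix measure on a space with an atomic filtration, and let $M_S\ge0$ be matrices indexed by the atoms. If $\sum_{S\subset S_0}W(S)M_SW(S)\le W(S_0)$ for all atoms $S_0$, then $\sum_S|M_S^{1/2}\int_SdW\,f|^2\le C_d\|f\|_{L^2(W)}^2$.

\begin{lemma}\label{carl}
Let $a_Q$ be seminorms on $\V$ with $\sum_{Q\subset P}a_Q(v)^2\le\|1_{C_1P\cap Z_{k(P)}}v\|^2$ for all $P\in\D$, $v\in\V$. If $\Lambda\ge2C_1$, then $\sum_Qa_Q(u_Q)^2\lesssim\|u\|^2$.
\end{lemma}

\begin{proof}
Since $a_Q(v)$ depends only on $v|_{Z_{k(Q)}}$, the number $a_Q(u_Q)$ is well defined. By John's theorem we may assume that the $a_Q^2$ are Hermitian forms. Fix $\nu$ and $S\in\D^\nu$ of side $2^{-l}$. Consider the maximal $P\in\D$ with $k(P)\ge l$ and $\Lambda P\subset S$. Unless $P$ has the least possible level, $\dist(y,S^c)\approx2^{-k(P)}$ on $C_1P$. So the cubes $C_1P$ have bounded overlap and
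$$
\sum_{Q:\ S_Q\in\D^\nu,\ S_Q\subset S}a_Q(v)^2\lesssim\|1_{S\cap Z_l}v\|^2.
$$
The sets $S\cap Z_l$, together with the sets $\{k(z)=i\}$, $i<l$, are the atoms of a filtration. Let $e_z$ be evaluation at $z$ in a basis of $\V$. Apply the quoted theorem with $dW=e_z^*e_z\,d\mu$ and $e_zf(z)=u(z)$ where $e_z\ne0$. The best approximation $v$ of $u$ on an atom satisfies $W(\cdot)v=\int dW f$, and the claim follows.
\end{proof}

An operator $T=\sum_{j=0}^JT_j$ between two spaces is \emph{admissible} if $T_j$ enlarges supports, in position, by at most $C2^{-j}$, and $|T_ju|_j\lesssim\|u\|$, $|T_j^*v|_j\lesssim\|v\|$. We write $T_{<k}$ and $T_{\ge k}$ for the partial sums. We say that $T$ \emph{satisfies testing} if
$$
\|1_QT_{\ge k}v\|\lesssim\|1_{CQ}v\|,\qquad Q\in\D_k,\ v\in\V_k.
$$

\begin{lemma}\label{btest}
If $T$ is admissible and satisfies testing, $\psi$ is a bump of level $k$ and $v\in\V_{k+1}$, then $\|T_{\ge k}(\psi v)\|^2\lesssim\int\psi|v|^2\,d\mu$.
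\end{lemma}

\begin{proof}
We may assume $\psi\le1$ and $|\nabla\psi|\le2^k$. By locality $\|[T_j,\psi]\|\lesssim2^{k-j}$. Hence, for $v\in\V_k$, testing bounds $\|T_{\ge k}(\psi v)\|$ by the norm of $v$ on the $C2^{-k}$-neighborhood of the support of $\psi$.

Now write $\psi=\sum_{i\ge0}\psi_i$ with $\psi_i=\min(\psi,2^{-i})-\min(\psi,2^{-i-1})$. Apply the preceding bound to $2^i\psi_i$ at level $k+i+c$, where the constant $c\ge1$ is so large that the neighborhood lies in $\{\psi\ge2^{-i-2}\}$. Estimating the other $i+c$ pieces $T_j$ one by one, we get
$$
\|T_{\ge k}(\psi_iv)\|\lesssim(i+c)\,2^{-i/2}\|v\|_{L^2(\psi\mu)}.
$$
Sum over $i$.
\end{proof}

\begin{prop}\label{split}
Let $T$ be admissible and let $T$, $T^*$ satisfy testing. For large $\Lambda$ we have $\|T\|\lesssim1+\Pi(T)+\Pi(T^*)$, where
$$
\Pi(T)^2=\sup_{\|f\|=1}\sum_{k}\sum_{Q\in\D_k}\beta_Q(T_{<k}f+T_{\ge k}f_Q)^2.
$$
\end{prop}

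\begin{proof}
Write
$$
\langle Tf,g\rangle=\langle TS_0f,S_0g\rangle+\sum_{k=0}^J\Big(\langle TS_{k+1}f,(S_{k+1}-S_k)g\rangle+\langle(S_{k+1}-S_k)f,T^*S_kg\rangle\Big).
$$
Lemma \ref{btest} bounds the first term. By Lemma \ref{osc} and symmetry it suffices to estimate $\sum_k\beta^k(TS_if)^2$ with $i=k$ or $i=k+1$. We have
$$
TS_if=(T_{<k}f+T_{\ge k}f_Q)+T_{\ge k}(S_if-f_Q)-\sum_{j<k}\sum_{l\ge i}T_j(S_{l+1}-S_l)f.
$$
The second term has norm $\lesssim\gamma_Q(f)$ on $4Q$, by Lemmas \ref{osc} and \ref{btest}. By duality and Lemma \ref{osc}, $\|T_j(S_{l+1}-S_l)f\|\lesssim2^{-\ep(l-j)}\beta^l(f)$. So the third term has norm $\lesssim\sum_{l\ge k}2^{-\ep(l-k)}\beta^l(f)$. Both errors are square summable.
\end{proof}

\subsection{Proof of Theorem \ref{general}: reduction to model operators}

Normalize $\fA+\fT+\fT^*\le1$. A kernel bounded by $r^{-s}1_{|x-y|\le Cr}$ defines an operator of norm $\lesssim1$, as one sees by cutting into cubes of side $r$. So we may discard any bounded range of scales and use smooth truncations. After a dilation it suffices to bound $T=\sum_{j=0}^JT_j$, where $T_j$ has kernel
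$$
K_j(x,y)=K(x,y)\,\varphi_j(x-y),\qquad\varphi_j=\varphi(2^j\cdot)-\varphi(2^{j+1}\cdot),
$$
and $K$ and its transpose are of finite type on $[2^{-J},100n]$. Here $\varphi$ is smooth, equals $1$ on $B(0,1/2)$ and vanishes off $B(0,1)$.

The operator $T$ is admissible by the H\"older estimates, and $T,T^*$ satisfy testing. As $T$ enlarges supports by at most $1$, it is enough, after translations, to bound it for the measures $\psi\sigma,\psi\omega$. Here $\psi$ is a bump of level $0$, equal to $1$ on $[-2,2]^n$ and supported in $[-3,3]^n$. These measures inherit testing by Lemma \ref{btest}, whose proof does not use bounded support. We call them again $\sigma,\omega$. By Proposition \ref{split} and symmetry, we must show $\Pi(T)\lesssim1$.

Take the space given by the finite type condition for $E=B(0,100n)$. From now on $\PP$ denotes its tensor product with the polynomials of degree at most $\kappa$ in a second variable $\xi\in\re^n$. Put
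$$
\|h\|_Q=\sup_{4Q\times4Q}|h(x,\xi)|,\qquad[h]_Q=\inf_{c\in\mathbb C}\|h-c\|_Q,\qquad w_Q=\omega(4Q)^{1/2}.
$$
By \eqref{FT1} there is $D$ such that, for $z,Q\in\D$ with $x_z\in CQ$ and $d=k(z)-k(Q)\ge0$,
\begin{equation}\label{doub}
2^{-Dd}\|h\|_Q\lesssim\|h\|_z\lesssim\|h\|_Q,\qquad[h]_z\lesssim2^{-2\ep d}\|h\|_Q .
\end{equation}

A \emph{model operator} is $U=\sum_{j=0}^JU_j:L^2(\sigma)\to\ell^2(\D)$, with kernels $U_j(z,y)$ vanishing for $k(z)<j$, together with linear functionals $\lambda_z$ on $\PP$ and elements $p_{j,z}(y)\in\PP$ for $k(z)>j$. We require that $U_j(z,y)$ and $p_{j,z}(y)$ vanish if $|x_z-y|>C_02^{-j}$, where $C_0\ge1$. We also require the following, with $d=k(z)-j>0$.
\begin{enumerate}
\item[(M1)] $|\lambda_z(h)|\lesssim w_z[h]_z$.
\item[(M2)] $|U_j(z,y)-\lambda_z(p_{j,z}(y))|\lesssim w_z2^{js-\kappa d}$. Also $\|p_{j,z}(y)-p_{j,z'}(y)\|_z\lesssim2^{js-\kappa d}$ if $x_{z'}\in5z$ and $k(z')-k(z)\in\{0,1\}$.
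\item[(M3)] For the seminorm $[\,\cdot\,]_z$, the map $y\mapsto p_{j,z}(2^{-j}y)$ has $C^\ep$ norm $\lesssim2^{js-\ep d}$.
\item[(M4)] $|U_j^*v|_j\lesssim2^{-\ep(i-j)}\|v\|$ if $v$ is supported on $\D_i$, $i\ge j$.
\item[(M5)] $\|1_QU_{\ge k}1\|^2\lesssim\sigma(CQ)$ for $Q\in\D_k$.
\end{enumerate}
We view $Z=\D$ as a space, with counting measure and $\V=\{\lambda(h):h\in\PP\}$, where $\lambda(h)=(\lambda_z(h))_z$. By (M4), $\|1_{Z_i}U_j\|\lesssim2^{-\ep(i-j)}$. Hence $U$ is admissible, and
\begin{equation}\label{sq}
\sum_j|U_j^*g|_j^2\lesssim\|g\|^2.
\end{equation}
By Cauchy--Schwarz and $\fA\le1$, condition (M4) for $i>j$ holds whenever
\begin{equation}\label{suff}
\|U_j(z,2^{-j}\cdot)\|_{C^\ep}\lesssim w_z2^{js-\ep d}.
\end{equation}

\begin{prop}\label{model}
Model operators have norm $\lesssim1$.
\end{prop}

Let us deduce $\Pi(T)\lesssim1$. Fix $f$. For $z\in\D_k$ choose a linear functional $\lambda_z$ on $L^2(\omega)$ with $|\lambda_z|\le\beta_z$, with equality at $T_{<k}f+f_zT_{\ge k}1$. It acts on $h\in\PP$ through $h(x,x)$, and (M1) holds. The number $b_z=\lambda_z(T_{\ge k}1)$ satisfies $|b_z|^2\lesssim\sigma(Cz)$. Let $\psi_z$ be a bump of level $k$, equal to $1$ on $Cz$ and supported in $2Cz$. Define, with $0/0=0$,
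$$
U_j(z,y)=\lambda_z(K_j(\cdot,y))\quad(j<k),\qquad U_k(z,y)=b_z\,\psi_z(y)\Big/\int\psi_z\,d\sigma .
$$
By \eqref{bump}, $\beta_z(T_{<k}f+f_zT_{\ge k}1)\le|Uf(z)|+C\gamma_z(f)$. So we only need to check that $U$ is a model operator.

Condition (M5) follows from Lemma \ref{osc}$(i)$, since $U_{\ge l}1(z)=\lambda_z(T_{\ge l}1)$ for $k(z)\ge l$. The H\"older estimate in $x$ gives $|U_j(z,y)|\lesssim w_z2^{js-2\ep d}$. Its geometric mean with the H\"older estimate in $y$ gives \eqref{suff}. For $i=j$, (M4) follows from \eqref{bump}.

Set $p_{j,z}=0$ if $d$ is below a large constant. Otherwise let $p_{j,z}(y)$ be the image of $F(x,\xi)=K(x,y)\varphi_j(\xi-y)$ under a linear projection from the bounded functions on $4z\times4z$ onto $\PP$, of norm at most $\dim\PP$. By \eqref{FT2} and Taylor's formula in $\xi$, $F$ is within $C2^{js-\kappa d}$ of an element of $\PP$ on $10z\times10z$. This gives (M2), and (M3) is obtained like \eqref{suff}.

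\subsection{Proof of Proposition \ref{model}}

\begin{lemma}\label{hi}
Every model operator satisfies $\Pi(U)\lesssim1$ for large $\Lambda$.
\end{lemma}

\begin{proof}
Take $C_2$ large and put $\sigma_Q=\sigma(C_2Q)$, $W_Q=\omega(C_2Q)^{1/2}$. Then $2^{k(Q)s}\sigma_Q^{1/2}W_Q\lesssim1$, and $\sum_{Q\in\D_k,\,Q\subset P}W_Q^2\lesssim W_P^2$. Terms below with a vanishing denominator are zero and are omitted.

Let $Q\in\D_k$, $j<k$, $x_z\in4Q$ and $k(z)\ge k$. Telescoping along the ancestors of $z$, by (M1), (M2) and \eqref{doub},
$$
|U_j(z,y)-\lambda_z(p_{j,Q}(y))|\lesssim w_z\,2^{-\ep(k(z)-k)}\,2^{js-\kappa(k-j)}.
$$
Therefore
\begin{equation}\label{high}
\beta_Q(U_j1)\lesssim W_Q\,2^{js-\kappa(k-j)}\,\sigma_{Q_j}.
\end{equation}
By (M4), $\|1_{4P\cap Z_k}U_j(f-f_P)\|\lesssim2^{-\ep(k-j)}\gamma_P(f)$ for $P\in\D_j$. So, with a square summable error, we may replace $U_{<k}f$ by $\sum_{j<k}f_{Q_j}U_j1$.

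Fix $2s<M<2\kappa$. Let $l$ be the largest $j\in[0,k]$ maximizing $2^{Mj}\sigma_{Q_j}$ and put $R=R(Q)=Q_l$. If $Q\subset P\subset R(Q)$ then $R(P)=R(Q)$. It remains to square and sum
$$
\underbrace{|f_R|\,\beta_Q(U1)}_{I}+\underbrace{\sum_{j<k}|f_{Q_j}-f_R|\,\beta_Q(U_j1)}_{II}+\underbrace{|f_Q-f_R|\,\beta_Q(U_{\ge k}1)}_{III}.
$$
Below, $c>0$ depends on $s,M,\kappa$.

\emph{Term $I$.} Let $P\in\D_p$ and $R(Q)\subset P$. For $j<p$ we have $\sigma_{Q_j}\le2^{M(k-j)}\sigma_P$, so $\beta_Q(U_j1)\lesssim2^{-c(k-j)}\sigma_P^{1/2}W_Q/W_P$. With (M5) and Lemma \ref{osc}$(i)$ for $U_{\ge p}1$, this gives $\sum_{R(Q)\subset P}\beta_Q(U1)^2\lesssim\sigma_P$. Lemma \ref{carl} applies.

\emph{Term $II$.} Pairing with a bump gives $\sigma_{Q_{i+1}}^{1/2}|f_{Q_i}-f_{Q_{i+1}}|\lesssim\gamma_{Q_i}(f)+\gamma_{Q_{i+1}}(f)$. For $j<l$ use $\sigma_{Q_j}\le2^{M(l-j)}\sigma_R$. For $j>l$ use
\begin{equation}\label{light}
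2^{js}\sigma_{Q_j}^{1/2}\le2^{-c(j-l)}\,2^{ls}\sigma_R^{1/2}\lesssim2^{-c(j-l)}/W_R .
\end{equation}
In both cases, with $j'=\min(j,l)$, \eqref{high} bounds the $j$-th summand by a constant times $2^{-c(k-j')}(W_Q/W_{Q_{j'}})\sum_{i=j'}^k\gamma_{Q_i}(f)$. Hence
$$
II\lesssim\sum_{i\le k}2^{-c(k-i)}\,\frac{W_Q}{W_{Q_i}}\,\gamma_{Q_i}(f),
$$
with a smaller $c$. This is square summable.

\emph{Term $III$.} Fix $R$, let $\mathcal F=\{Q:R(Q)=R\}$ and $m_Q=\beta_Q(U_{\ge k}1)$. If $Q\subset P$ are in $\mathcal F$ and $k(P)\le j<k$, then \eqref{high} and \eqref{light} give $\beta_Q(U_j1)\lesssim2^{-c(k-l)}\sigma_P^{1/2}W_Q/W_R$. As for $I$, it follows that $\sum_{Q\in\mathcal F,\,Q\subset P}m_Q^2\lesssim\sigma_P$ for $P\in\mathcal F$, and hence for all $P$.

Let $\tilde u_Q$ be the $\sigma$-average of $u$ against a bump equal to $1$ on $C_2Q$ and supported in $2C_2Q$. Then $m_Q|\tilde u_Q-u_Q|\lesssim\gamma_Q(u)$, so by Lemma \ref{carl}
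\begin{equation}\label{emb}
\sum_{Q\in\mathcal F}m_Q^2|\tilde u_Q|^2\lesssim\|u\|^2.
\end{equation}
Let $\mathcal F'$ consist of the cubes $P$ such that $4P$ meets $2C_2Q$ for some $Q\in\mathcal F$ of the same level. Apply \eqref{emb} to
$$
u=1_{2C_2R}(S_lf-f_R)+\sum_{P\in\mathcal F'}D_Pf .
$$
By Lemma \ref{osc}, $\|u\|^2\lesssim\gamma_R(f)^2+\sum_{\mathcal F'}\beta_P(f)^2$. Each $P$ lies in boundedly many families $\mathcal F'$, so these bounds sum over $R$ to $C\|f\|^2$. For $Q\in\mathcal F$, the function $f-f_R-u$ is on $2C_2Q$ a sum of terms $D_Pf$ with $k(P)>k$. Thus
$$
m_Q|\tilde f_Q-f_R-\tilde u_Q|\lesssim\sum_{i>k}2^{-\ep(i-k)}\Big(\sum_{P\in\D_i,\ P\subset CQ}\beta_P(f)^2\Big)^{1/2},
$$
which is square summable over $Q$. So is $m_Q|\tilde f_Q-f_Q|$.
\end{proof}

\begin{lemma}\label{lo}
A model operator has norm $\lesssim1$ if
\begin{equation}\label{DT}
\|1_QU_{\ge k}^*v\|\lesssim\|1_{CQ\cap Z_k}v\|,\qquad Q\in\D_k,\ v\in\V.
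\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{split} and Lemma \ref{hi} it suffices to bound $\Pi(U^*)$. From \eqref{sq} and Lemma \ref{osc}$(ii)$,
$$
\sum_k\Big(\sum_{j<k}\beta^k(U_j^*g)\Big)^2\lesssim\|g\|^2 .
$$
This takes care of $U_{<k}^*g$. For $Q\subset P\in\D_p$ write $U^*_{\ge k}=U^*_{\ge p}-\sum_{p\le j<k}U_j^*$. The same estimate, locality and \eqref{DT} show that $a_Q(v)=\beta_Q(U^*_{\ge k}v)$ satisfies the hypothesis of Lemma \ref{carl}. This takes care of $U^*_{\ge k}g_Q$.
\end{proof}

We now prove Proposition \ref{model} by induction on the \emph{rank} $\dim(\PP/\mathcal N)$, where $\mathcal N=\bigcap_z\ker\lambda_z$. The model constants grow at each step, but there are at most $\dim\PP$ steps. Multiplying the output and the $\lambda_z$ by $1_{CQ\cap Z_k}$, and deleting the pieces with $j<k$, gives a model operator of no larger rank. So \eqref{DT} will follow once we prove
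\begin{equation}\label{goal}
\|U^*g\|\lesssim\|g\|,\qquad g=\lambda(h),\quad h\in\PP,
\end{equation}
assuming that model operators of smaller rank are bounded. We may suppose $g\ne0$; in rank zero there is nothing to prove. The idea is that $h$ can be removed from the model at the scales where $g$ is much smaller than the size of $h$ suggests, while at the other scales the H\"older continuity of $h$ suffices.

\emph{Step 1: a rank one correction.} Let $\|p\|'_Q=\inf_{q\in\mathcal N}\|p-q\|_Q$. Since $\mathcal N$ contains the constants, (M1) and \eqref{doub} give, with the notation there,
\begin{equation}\label{quot}
|g(z)|\lesssim w_z\|h\|_z',\qquad 2^{-Dd}\|h\|'_Q\lesssim\|h\|'_z\lesssim2^{-2\ep d}\|h\|'_Q .
\end{equation}
Choose functionals $\ell_z$ with $\ell_z(h)=1$ and $|\ell_z(p)|\le\|p\|_z'/\|h\|'_z$. Let $E_j$ have kernel $g(z)\,\ell_z(p_{j,z}(y))$ for $k(z)>j$, and zero otherwise. By (M3) it satisfies \eqref{suff}.

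Fix $C_3\ge2C_0+4$. For the cubes $Q\in\D_j$ for which the numerator is not zero, put
$$
\eta_Q=\frac{\|1_{C_3Q\cap Z_j}\,g\|^2}{(\|h\|_Q')^2\,\omega(7C_3Q)},
$$
and let $i(Q)$ be the least $i\ge0$ with $\eta_Q\ge2^{-i}$. For the other cubes $E_j1_Q=0$. By (M3), \eqref{quot} and $\fA\le1$, the level $j+d$ contributes at most $C2^{-2\ep d}\min(1,2^{2Dd}\eta_Q)$ to the squared Hilbert--Schmidt norm of $E_j1_Q$. Hence, for some $c>0$,
\begin{equation}\label{small}
\|E_j1_Q\|\lesssim2^{-c\,i(Q)}.
\end{equation}

\emph{Step 2: the splitting.} Define the $1$-Lipschitz function
$$
\tau(y)=\max_Q\,2^{-i(Q)/\ep}\Big(2^{-k(Q)}-\frac{|y-x_Q|_\infty}{C_3}\Big)_+
$$
and the increasing sequence of bumps $\theta_j=\min\{1,(2^j\tau/(2C_0)-1)_+\}$. If $\theta_j(y)>0$ and $|x_z-y|\le C_02^{-j}$, then $\frac12\tau(y)\le\tau(x_z)\le\frac32\tau(y)$. Write $U=E+H+U'$, where
$$
E=\sum_jE_j(1-\theta_j),\qquad H=\sum_jU_j\theta_j,\qquad U'=\sum_j(U_j-E_j)(1-\theta_j).
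$$

\emph{Step 3: $E$ is bounded.} Consider the cubes $Q\in\D_j$ with $i(Q)=i$ on which $\theta_j\not\equiv1$. On $C_3Q$ we have $2^{-i/\ep}2^{-j}\lesssim\tau\lesssim2^{-j}$. So the cubes $C_3Q$, over all $j$, have overlap $\lesssim1+i$. By \eqref{small}, $\|E\|\lesssim\sum_i(1+i)2^{-ci}\lesssim1$. The same bound holds for each $E_{\ge k}$.

\emph{Step 4: $\|H^*g\|\lesssim\|g\|$.} For $t=0,1,\dots$ let $g_t$ be the restriction of $g$ to $\{2^{k(z)}\tau(x_z)\ge2^t\}$. For fixed $t$ the sets $\{2^t\le2^j\tau/(2C_0)<2^{t+1}\}$ are disjoint, and $U_j^*g=U_j^*g_t$ on the $j$-th one. By \eqref{sq}, $\|H^*g\|\lesssim\sum_t\|g_t\|$.

If $g_t(z)\ne0$, there is $Q$ with $x_z\in2C_3Q$ and $k(z)\ge k(Q)+t+i(Q)/\ep$. By Vitali's lemma we may take $Q$ in a family $\mathcal G_i$ of cubes with $i(Q)=i$ and with the $2C_3Q$ disjoint, at the price of replacing $2C_3$ by $6C_3$. Then \eqref{quot} and $\eta_Q\ge2^{-i}$ give
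$$
\|g_t\|^2\lesssim\sum_i\sum_{Q\in\mathcal G_i}2^{-4\ep t-4i}\,(\|h\|'_Q)^2\,\omega(7C_3Q)\lesssim2^{-4\ep t}\|g\|^2 .
$$

\emph{Step 5: $U'$ is a model operator of smaller rank.} Use the functionals $\lambda_z-g(z)\ell_z$, which vanish on $\mathcal N$ and on $h$, and the elements $(1-\theta_j(y))p_{j,z}(y)$. Conditions (M1)--(M4) follow from \eqref{quot}, \eqref{suff} and \eqref{bump}. By Step 3, it remains to check (M5) for $H$. With $\zeta_i=\theta_i-\theta_{i-1}$,
$$
H_{\ge k}1=U_{\ge k}\theta_k+\sum_{i>k}U_{\ge i}\zeta_i.
$$
The function $U_{\ge i}\zeta_i$ lives where $\tau(x_z)\approx2^{-i}$, so these functions have bounded overlap. By Lemma \ref{btest}, after a cutoff, $\|1_QU_{\ge i}\zeta_i\|^2\lesssim\int_{CQ}\zeta_i\,d\sigma$, and similarly for $\theta_k$. As $\theta_k+\sum\zeta_i\le1$, (M5) follows.

The induction hypothesis bounds $U'$. This proves \eqref{goal}, Proposition \ref{model} and Theorem \ref{general}. \qed

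\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{sec:ell}

\subsection{The class of elliptic operators}

Ellipticity means ${\rm Re}\,A\xi\cdot\bar\xi\ge c|\xi|^2$ and $A\in L^\infty$. For real $A$, and in cases $(a)$--$(d)$, the kernels $t^i\partial_t^ip_t$ have Gaussian bounds and Gaussian H\"older estimates in both variables; see \cite{AMT}, \cite[Chapter 1]{AT} and, for $(d)$, \cite{ERS}. These bounds are equivalent to De Giorgi's estimate for $L$ and $L^*$ \cite{AT}. Writing $\|u\|_r$ for the $L^2$ mean of $u$ over $B(x,r)$, we therefore have
\begin{equation}\label{DG}
\sup_{B(x,r/2)}|u|+r^\delta[u]_{C^\delta(B(x,r/2))}\lesssim\|u\|_r+r^2\sup_{B(x,r)}|Lu| .
\end{equation}
Integrating in $t$, the kernel \eqref{K} is standard and
\begin{equation}\label{LK}
|L_x^iK(x,y)|\le C_i|x-y|^{-s-2i},\qquad i\ge0.
\end{equation}
We shall also use the following stability property.
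\begin{enumerate}
\item[(S)] If $A_\nu\to A$ locally in measure, with uniform ellipticity and heat kernel bounds, then the kernels \eqref{K} converge locally uniformly off the diagonal.
\end{enumerate}
Indeed, the resolvents, and hence the semigroups, converge strongly in $L^2$. The heat kernels are equicontinuous, and dominated convergence applies.

\subsection{Auxiliary lemmas}

We say that $(H_\kappa)$ holds on $I$ if there are $C,D$ with the following property. For each ball $E$ of radius $b\in I$ there is a space $\HH$ of solutions of $Lh=0$ in $\Omega=3E$, containing the constants and of dimension at most $C$, such that for $x\in E$ and $r\in I$, $r\le b$,
\begin{align}
\|h\|_R&\le C(R/r)^D\|h\|_r, &&h\in\HH,\ r\le R\le4b,\label{H1}\\
\dist_r(u,\HH)&\le C(r/R)^\kappa\|u\|_R,&&Lu=0\text{ in }B(x,R),\ r\le R\le b.\label{H2}
\end{align}
Here means are taken over $\Omega\cap B(x,R)$, and $\dist_r$ refers to $\|\cdot\|_r$.

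\begin{lemma}\label{harm}
Fix $\kappa$. Property $(H_\kappa)$ holds on $(0,\infty)$ in cases $(a)$ and $(b)$, and in case $(c)$ with smallness depending also on $\kappa$. In case $(d)$ it holds on some intervals $(0,r_0]$ and $[r_1,\infty)$. The exponent $D$ depends only on $n$, $\kappa$ and ellipticity.
\end{lemma}

\begin{proof}
$(a)$ All solutions belong to the span $\HH$ of $1$ and the bi-Lipschitz function $\int^x1/A$.

$(b)$ We use the following facts from \cite[Chapters 3, 5 and 16]{AIM}. Set $A=I$ off $\Omega$. The real solutions in a disc are the real parts of the solutions of an equation
$$
f_{\bar z}=\mu f_z+\nu\overline{f_z},\qquad|\mu|+|\nu|\le k<1,
$$
with $\mu=\nu=0$ off $\Omega$. Each such $f$ is $F\circ\chi$, with $F$ holomorphic and $\chi$ a quasiconformal map of the plane. The map $\chi$ depends on $f$ but is uniformly quasisymmetric. If ${\rm Im}f(x)=0$, the Caccioppoli and Poincar\'e inequalities and local boundedness give $\sup_{B(x,r/2)}|f|\lesssim\|{\rm Re}f\|_r$.

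Since the Beurling transform is unitary on $L^2$, a Neumann series gives, for each polynomial $P(z)$ of degree at most $d$, a unique entire solution $f=P+O(1/z)$. These form a real space $\mathcal F$ of dimension $2d+2$. A nonzero $f\in\mathcal F$ is a constant times a product of at most $d$ factors $\chi-\chi(z_i)$. Given $B(x,r)$, choose a concentric circle $\Gamma$ of radius in $(r/2,r)$ at distance at least $r/(8d)$ from the $z_i$. By quasisymmetry,
\begin{equation}\label{circle}
\sup_{B(x,2r)}|f|\lesssim\min_\Gamma|f|.
\end{equation}
So the complex span $\HH$ of ${\rm Re}\,\mathcal F$ satisfies \eqref{H1}.

Let $g$ solve the Beltrami equation in $B(x,R)$ with $|g|\le1$, and let $r\le R/4$. Pick distinct points $z_0,\dots,z_d\in B(x,r)$. Evaluation at these points is injective on $\mathcal F$, hence onto $\mathbb C^{d+1}$. So some $f\in\mathcal F$ agrees with $g$ there. Take $\Gamma$ as above for $B(x,R)$. If $|f|>1$ on $\Gamma$, then $f-g$ would have winding number at most $d$ along $\Gamma$ and at least $d+1$ zeros inside, all of positive index. This is impossible, so $|f|\lesssim1$ on $B(x,R)$ by \eqref{circle}. Factor $g-f=F\circ\chi$ and divide by $\prod(\chi-\chi(z_i))$. The maximum principle and quasisymmetry give $|g-f|\lesssim(r/R)^{c(d+1)}$ on $B(x,r)$, with $c=c(k)>0$. For large $d$ this yields \eqref{H2}.

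$(c)$, $(d)$ We follow the compactness method of \cite{AL}. Call a ball $B$ \emph{$\eta$-flat} if there is a constant matrix $A_0$, with ellipticity controlled by that of $A$, such that every solution $u$ in $B$ of either equation is, in $L^2$ mean over $\frac12B$, within $\eta\|u\|_B$ of a solution of the other.

Given $\eta$, all balls are $\eta$-flat if $\|A\|_{\rm BMO}$ is small. In case $(d)$, all small and all large balls are $\eta$-flat. Indeed, rescale a sequence of counterexamples to the unit ball. A subsequence of the coefficients converges to a constant $A_0$, either in $L^1$ or in the sense of periodic homogenization \cite[Chapter 2]{Sh}. In both cases weak limits of solutions are $A_0$-solutions, and solutions of Dirichlet problems converge weakly. Caccioppoli's inequality and Rellich's theorem give a contradiction.

Fix an integer $d\ge\kappa$. If $B(x,r)$ is $\eta$-flat and $Lu=0$ there, project $u$ onto the $A_0$-solutions in $L^2(B(x,r/2))$. Let $q_ru$ be the Taylor polynomial of degree $d$ at $x$ of the projection. The map $q_r$ is linear. Its values are $A_0$-harmonic polynomials of degree at most $d$, and these form a space whose dimension does not depend on $A_0$. Moreover,
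\begin{equation}\label{tay}
\|q_ru\|_r\le C\|u\|_r,\qquad\|u-q_ru\|_{tr}\le C(t^{d+1}+\eta\,t^{-n/2})\|u\|_r\quad(t\le1/4).
\end{equation}
Using flatness of $2\Omega$, approximate an orthonormal basis of such polynomials by $L$-solutions in $\Omega$, keeping the constant one. Let $\HH$ be their span.

Choose $\rho$ small and then $\eta$ small. Since each $h\in\HH$ is close to a polynomial, $\|h\|_{4b}\lesssim\|h\|_b$, and
\begin{equation}\label{slow}
\|h\|_r\le\rho^{-d-1/2}\|h\|_{\rho r}
\end{equation}
holds for $r=b$. If it holds at $r$, then \eqref{tay} gives $\|h-q_rh\|_{\rho r}\le C\rho^{1/2}\|h\|_{\rho r}$, and so
$$
\|h\|_{\rho^2r}\ge c\rho^d\|q_rh\|_{\rho r}-C\rho^{2d+2}\|h\|_r\ge\rho^{d+1/2}\|h\|_{\rho r}.
$$
Thus \eqref{slow} propagates along $r=\rho^ib$ as long as the balls are flat, and \eqref{H1} follows. At these radii we also get $\|h\|_r\le C_\rho\|q_rh\|_r$. By dimension, $q_r$ maps $\HH$ onto the $A_0$-harmonic polynomials of degree at most $d$. Given a solution $u$, choose $h\in\HH$ with $q_rh=q_ru$. Then
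$$
\|u-h\|_{tr}\le C_\rho(t^{d+1}+\eta\,t^{-n/2})\|u\|_r\le t^d\|u\|_r
$$
if $t$ is a suitable power of $\rho$ and $\eta$ is small. Iteration gives \eqref{H2}.
\end{proof}

The kernel $K$ is not $L$-harmonic, so $\HH$ must be enlarged. Put $\|u\|_{N,r}=\sum_{i<N}r^{2i}\|L^iu\|_r$.

\begin{lemma}\label{poly}
Fix $N\ge1$, and assume the conclusion of Lemma \ref{harm} for finitely many $\kappa$, depending on $N$, $n$ and ellipticity. After increasing $r_1$ in case $(d)$, for $E,b,x,r$ as above there is a space $\PP_N$ of solutions of $L^Nh=0$ in $\Omega$, independent of $x$ and $r$, containing the constants and of bounded dimension, such that:
\begin{enumerate}
\item[$(i)$] \eqref{H1} holds on $\PP_N$ with some exponent $D_N$, and $\|h\|_{N,r}\lesssim\|h\|_r$;
\item[$(ii)$] if $r\le R\le b$ and $R^{2i}|L^iv|\le1$ in $B(x,R)$ for $i\le N$, then $\|v-h\|_{N,r}\lesssim(r/R)^{2N}$ for some $h\in\PP_N$.
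\end{enumerate}
\end{lemma}

\begin{proof}
Start from $\PP_0=\{0\}$ and $D_0=0$. Take $\HH$ from $(H_\kappa)$ with $\kappa=D_{N-1}+2N+4$, and let $\PP_N=\HH+G\PP_{N-1}$, where $G$ solves the Dirichlet problem for $L$ in $\Omega$. Subtracting from $u$ the solution of a Dirichlet problem in $B(x,r)$, we get from \eqref{H2}, for a fixed small $t$,
\begin{equation}\label{exc}
\dist_{tr}(u,\HH)\le t^{\kappa-1}\dist_r(u,\HH)+Cr^2\|Lu\|_r .
\end{equation}
For $h\in\PP_N$ we have $\dist_{4b}(h,\HH)\lesssim b^2\|Lh\|_{4b}$. Iterating \eqref{exc}, and using $(i)$ for $Lh\in\PP_{N-1}$, we obtain
\begin{equation}\label{near}
\dist_r(h,\HH)\lesssim r^2\|Lh\|_r .
\end{equation}
Use this at radius $R$, together with \eqref{H1} for $\HH$ and $\PP_{N-1}$. It gives $\|h\|_R\lesssim(R/r)^{D_N}\|h\|_{N,r}$ with $D_N=D+D_{N-1}+n+2$.

By induction, $\|h\|_{N,r}\lesssim\|h\|_r+r^2\|Lh\|_{r/3}$. For a cutoff $\psi$ we have $\int\psi|Lh|^2=\int A\nabla h\cdot\nabla\overline{(\psi Lh)}$. Caccioppoli's inequality for $h$ and $Lh$ then gives $r^4\|Lh\|_{r/3}^2\lesssim\|h\|_r^{1/2}\|h\|_{N,r}^{3/2}$. Absorbing, we get $(i)$.

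For $(ii)$, the induction hypothesis gives $e_r\in\PP_{N-1}$ with $r^2\|Lv-e_r\|_{N-1,r}\lesssim(r/R)^{2N}$, and we may take $e_R=0$. In particular $r^2\|Lv-e_r\|_r\lesssim(r/R)^{2N}$, which is also true when $N=1$. Let $\Delta(r)=\dist_r(v-Ge_r,\HH)$. Apply \eqref{exc} to $v-Ge_r$ and \eqref{near} to $G(e_r-e_{tr})$. This gives
$$
\Delta(tr)\le t^{\kappa-1}\Delta(r)+C(r/R)^{2N},
$$
so $\Delta(r)\lesssim(r/R)^{2N}$.
\end{proof}

\subsection{The proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Take $2N>n$ and apply Lemma \ref{poly} on a fixed dilate of the ball $E$. By repeated use of \eqref{DG}, part $(i)$ gives \eqref{FT1}. Part $(ii)$, applied to a multiple of $K(\cdot,y)$ with $R=|x-y|/2$, gives \eqref{FT2} with $\kappa=2N>s$, by \eqref{LK} and \eqref{DG}. The transposed kernel corresponds to the transposed matrix, which satisfies the same assumptions. Theorem \ref{general} applies.
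\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For a constant matrix the kernel of $L^{-z/2}$ is a nonzero multiple of $q(x-y)^{(z-n)/2}$, where $q$ is a quadratic form with positive real part. By (S), rescaling and compactness, $|K(x,y)|\gtrsim|x-y|^{-s}$ when $\|A\|_{\rm BMO}$ is small.

Partition the complement of the diagonal into products $S\times S'$ of dyadic cubes of equal side $2^{-j}$, whose distance is comparable to a large fixed multiple of $2^{-j}$. The kernel is nearly constant on each product, so $\sigma(S)\omega(S')\lesssim\fN^22^{-2js}$. The diagonal is null for $\sigma\times\omega$, so by Cauchy--Schwarz
$$
\sigma(B)\omega(B)=\sum\sigma(S\cap B)\,\omega(S'\cap B)\lesssim\fN\sum_{2^{-j}\lesssim r(B)}2^{-js}\,\sigma(B)^{1/2}\omega(B)^{1/2}.
$$
Hence $\fA\lesssim\fN$.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{sec:counter}

If $A=A'(x_1,x_2,x_3)\oplus I$, then on $\re^3\times\{0\}$ the heat kernel is $(4\pi t)^{-(n-3)/2}$ times that of $A'$. So it suffices to work in $\re^3$, with $s>1$ and
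$$
K_A(x,y)=\int_0^\infty\cos(\log t)\,t^{(3-s)/2}\,p_t(x,y)\,\frac{dt}t .
$$
This kernel still satisfies \eqref{LK} and (S). For $r\in\mathbb G=e^{\pi\mathbb Z}$ we have $K_{A(\cdot/r)}(rx,ry)=r^{-s}K_A(x,y)$. Also $K_I(x,0)=c|x|^{-s}\cos(2\log|x|+c')$ with $c\ne0$.

In this section all matrices are real and symmetric. If $A=I$ outside a ball, $w_\xi$ denotes the entire solution with $w_\xi-\xi\cdot x\in\dot H^1$. Suppose that $\dv j=0$ and $j\cdot\nabla u\ge c(|j|^2+|\nabla u|^2)$. Then $u$ is a solution for the elliptic matrix
\begin{equation}\label{mat}
A=\frac{j\otimes j}{j\cdot\nabla u}+I-\frac{\nabla u\otimes\nabla u}{|\nabla u|^2},
\end{equation}
where we put $A=I$ if $\nabla u=0$. This matrix equals $I$ where $j=\nabla u$.

\subsection{Auxiliary lemmas}

The first lemma gives an inclusion that screens off one linear field completely and lets another one in. Its frequency cascade is the one in the counterexamples to unique continuation of Miller \cite{Mil} and Mandache \cite{Man}; see also \cite{Fil}.

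\begin{lemma}\label{cloak}
There are an elliptic matrix $A_*$, an entire solution $u_*$ and a point $p\in B(0,1)$ such that $A_*=I$ and $u_*=x_1$ off $B(0,1)$, $A_*=I$ and $u_*=0$ near $p$, and $\nabla w_{e_2}(p)\ne0$.
\end{lemma}

\begin{proof}
We first work on $\{t\ge0\}\times\mathbb T^2$, with $u=a(t)\cos\theta+b(t)\cos2y$. The flux $j=(u_t,u_\theta,u_y/16)$ has divergence $(a''-a)\cos\theta+(b''-b/4)\cos2y$. Start with $a=e^{-t}$ and $b=0$. On a unit interval switch on $b$, up to a small multiple of $e^{-t/2}$. The identity
$$
\cos2y=\partial_\theta(\sin\theta\cos\theta\cos2y)+\partial_y(\sin^2\theta\sin2y)
$$
shows that the resulting divergence is removed by a change of $j$ that is small compared with $|u_\theta|$. Wait until $a\ll b$, and switch off $a$ in the same way, using
$$
\cos\theta=\partial_\theta(2\sin^22y\,\sin\theta)+\partial_y(\tfrac12\sin2y\cos2y\cos\theta).
$$
Next take $j=(u_t,0,\frac{b''}{4b}u_y)$ and raise $-b'/b$ from $1/2$ to $2$, so slowly that $b''>0$. At some time $t_0$ we reach $u=\lambda e^{-2(t-t_0)}\cos2y$ with $0<\lambda\le1/4$.

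Repeat the construction in the variables $(2(t-t_0),2y,2\theta)$, and so on. The condition preceding \eqref{mat} holds with a fixed constant. In the $k$-th stage $u$, $\nabla u$ and $j$ are $O(2^{-k})$. So we may extend $u$ and $j$ by zero for $t\ge2t_0$.

Now use cylindrical coordinates $(\rho,\theta,x_3)$, with $x_1=\rho\cos\theta$. Let $V(\rho,x_3)$ be the Newtonian potential of the circle $\{\rho=1/2,\ x_3=0\}$, and $\chi(\rho,x_3)$ a cutoff to a small neighborhood of it. For small $\eta$, the function $U=\rho-\eta\chi V$ satisfies $\dv(\rho\nabla U)\approx1$ in the half-plane, away from the pole. Choose a regular level curve $\Gamma$ around the pole, at a level near $1/4$, outside which $U>0$ and across which $U$ increases outwards. Outside the torus generated by $\Gamma$ put $u_*=U\cos\theta$. Let $j$ be $\nabla u_*$ with its angular component multiplied by $\rho\dv(\rho\nabla U)/U$. Then $\dv j=0$.

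Parametrize $\Gamma$ by $y\in\mathbb T$ so that the flux through the torus is a constant times $\cos\theta\,d\theta\,dy$. Identify an inner collar of the torus with $[0,2t_0]\times\mathbb T^2$. Put there the function and the flux constructed above, multiplied by positive constants so that values and normal fluxes match. Extend them by zero to the remaining solid torus $\Sigma$, and define $A_*$ by \eqref{mat}.

The construction is symmetric under $x_2\mapsto-x_2$. Hence $w_{e_2}$ is odd in $x_2$, and it is positive for $x_2>0$ by the maximum principle. So it is not constant in the connected set $\Sigma$.
\end{proof}

\begin{lemma}\label{blow}
Let $A=I$ off a ball, $r\to0$ and $q_r\to q$. Suppose that, in a fixed ball around $q$, $-\dv(A(\frac{x-q_r}r)\nabla v_r)=F_r$ with $F_r$ uniformly bounded, and that $v_r\to v$ uniformly. Then, with $\xi=\nabla v(q)$, locally uniformly in $x$,
$$
r^{-1}\big(v_r(q_r+rx)-v_r(q_r)\big)\longrightarrow w_\xi(x)-w_\xi(0).
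$$
\end{lemma}

\begin{proof}
Let $v_r^0$ solve $-\Delta v_r^0=F_r$ with the boundary values of $v_r$. These functions are locally bounded in $C^{1,1/2}$. The energy estimate gives $\|\nabla(v_r-v_r^0)\|_2^2\lesssim r^3$. So $v_r^0\to v$ in $C^1$ near $q$, and $r^{-1}(v_r-v_r^0)(q_r+r\,\cdot)$ is bounded in $\dot H^1$. Any weak limit $\phi$ satisfies $\dv A(\xi+\nabla\phi)=0$, so $\phi=w_\xi-\xi\cdot x$. The convergence is locally uniform by \eqref{DG}.
\end{proof}

\subsection{The construction}

A \emph{configuration} consists of a matrix $A$ equal to $I$ off a ball, measures $\sigma,\omega$ with finite disjoint supports, and an entire solution $u$ equal to $x_1$ off a ball, with $\|u\|_{L^2(\omega)}>0$. The ellipticity constants are fixed, and allow $A_*$ and all matrices close to $I$.

Let $T$ and $|T|$ have the untruncated kernels $K_A$ and $|K_A|$. Let $\fS$ be the best constant in $\||T|1_E\|_{L^2(\omega)}\le\fS\,\sigma(E)^{1/2}$ over all sets $E$, and $\fS^*$ the dual constant. Put
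$$
\Theta(u)=\|T^*u\|^2_{L^2(\sigma)}\big/\|u\|^2_{L^2(\omega)}.
$$
The quantities $\fA,\fS,\fS^*,\Theta$ are preserved by rigid motions and by $(\sigma,\omega)\mapsto(a\sigma,\omega/a)$. They are preserved by a dilation by $r\in\mathbb G$ if the mass of $\omega$ is multiplied by $r^{2s}$, as we shall always do.

\begin{prop}\label{step}
Given a configuration and $\epsilon>0$, there is another one with
$$
\fA'\le\max(\fA,1),\quad\fS'\le\max(\fS,1)+\epsilon,\quad\fS^{*\prime}\le\fS^*+\epsilon,\quad\Theta'\ge\Theta+1-\epsilon .
$$
\end{prop}

\begin{proof}
It suffices to obtain errors $O(\epsilon)$, with constants depending on the given configuration.

\emph{Step 1: screening.} Rotate the configuration so that $e_1$ becomes the direction of $\nabla w_{e_2}(p)$ in Lemma \ref{cloak}. Dilate it by a small $r\in\mathbb G$ and insert it into $A_*$ at $p$. The function $u_*$ is still a solution, and it vanishes on the support of $\omega$. As $r\to0$, the entire solution of slope $e_2$ for the new matrix converges locally uniformly to that for $A_*$. Subtract a suitable constant from it and call the result $W$. By Lemma \ref{blow}, the angle in $L^2(\omega)$ between $W$ and the transplanted $u$ tends to zero. By (S), we can fix $r$ so that $\fS,\fS^*$ change by at most $\epsilon$ and $\Theta(W)\ge\Theta-\epsilon$.

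\emph{Step 2: placing it at a zero of the kernel.} Choose $\lambda_0>0$ with $K_I(\lambda_0e_2,0)=0$. The gradient there is $c_0e_2\ne0$. Dilate the result of Step 1 by a small $\eta\in\mathbb G$ and center it at $\lambda e_2$. Call the result $(A_2,\sigma_2,\omega_2)$. By (S) and the intermediate value theorem, we may choose $\lambda=\lambda(\eta)\to\lambda_0$ with $K_{A_2}(\lambda e_2,0)=c_0\eta W(0)$. Lemma \ref{blow} and \eqref{LK} give
\begin{equation}\label{par}
K_{A_2}(\lambda e_2+\eta x,0)=c_0\eta\,(W(x)+o(1)),\qquad\eta\to0.
\end{equation}
Hence $k=\|K_{A_2}(\cdot,0)\|_{L^2(\omega_2)}\approx\eta^{s+1}$. Put $M=\lceil\epsilon/k\rceil$ and $a=Mk^2$. As $\eta\to0$,
\begin{equation}\label{num}
M\to\infty,\qquad Ma\to\epsilon^2,\qquad\omega_2(\re^3)/a\approx\eta^{s-1}/\epsilon\to0.
\end{equation}
This is where $s>1$ is used. Also $\fS,\fS^*,\Theta(W)$ converge to their values in Step 1. Fix a small $\eta$.

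\emph{Step 3: many copies around one atom.} Let $\ell\in\mathbb G$ be small. Take the dilates of $(A_2,a\sigma_2,\omega_2/a)$ by $\ell^j$, $1\le j\le M$. They sit in disjoint balls $B_j=B(\ell^j\lambda e_2,\ell^j\eta)$, and we put $A=I$ elsewhere. Add up their measures, and add to $\sigma$ a unit mass at the origin. This defines $\sigma',\omega'$ and $T'$.

Let $\ell\to0$ and consider the matrix of $T'$ in the orthonormal bases of point masses. By (S), each diagonal block converges to the operator of Step 2. Entries from $B_i$ to $B_j$ with $i<j$ tend to zero, by the size of the kernel. For $i>j$, the entries have the same limits as if the source were at the origin. The squared norm of $K_A(\cdot,0)$ on each $B_j$ tends to $k^2/a=1/M$. The copies have total $\sigma'$-mass $O(\epsilon^2)$. So, for small $\ell$, the column of the origin has norm $1+O(\epsilon)$, and the interaction between different copies has Hilbert--Schmidt norm $O(\epsilon)$.

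For sets $E$ that miss the origin, we get the testing constant $\fS+O(\epsilon)$. If $0\in E$, then $\||T'|1_E\|\le1+O(\epsilon)$ and $\sigma'(E)\ge1$. In the dual testing condition the copies contribute $\fS^*+O(\epsilon)$. The origin contributes
$$
\int_E|K_A(x,0)|\,d\omega'\le2M^{-1/2}\sum_j\omega'(E\cap B_j)^{1/2}\le4M^{-1/2}\,\omega'(E)^{1/2},
$$
because each atom of $\omega'$ in $B_j$ is much heavier than all later copies together.

A ball that meets only one copy and misses the origin satisfies the old Muckenhoupt bound. For any other ball $B$ with $\omega'(B)>0$, let $j$ be the first index with $B\cap B_j\ne\emptyset$. Then $r(B)\gtrsim\ell^j$, $\sigma'(B)\le2$ and $\omega'(B)\le2\ell^{2sj}\omega_2(\re^3)/a$. By \eqref{num}, $\fA'\le\max(\fA,1)$. Fix $\ell$.

\emph{Step 4: the new solution.} The centers of the $B_j$ lie in $\{x_1=0\}$. So the rescaled copies of $u_*$ glue to a solution $u_0$ that equals $x_1$ off $\bigcup B_j$ and vanishes on the support of $\omega'$. Let $W_j(\ell^j(\lambda e_2+\eta x))=W(x)$, and let $\chi_j$ be a smooth cutoff in $2B_j$ equal to $1$ near $\overline{B_j}$. For small $t>0$ put
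$$
u'=u_0+t\sum_j\ell^{-sj}\chi_jW_j,\qquad j'=A\nabla u_0+t\sum_j\ell^{-sj}(\chi_jA\nabla W_j+Y_j).
$$
Here $Y_j$ is smooth, compactly supported in $2B_j\setminus\overline{B_j}$, and $\dv Y_j=-\nabla\chi_j\cdot\nabla W_j$. It exists because $W_j$ is a solution in $2B_j$, so that the right side has mean zero.

Then $\dv j'=0$, and $j'=A\nabla u'$ outside these shells. In the shells both $j'$ and $\nabla u'$ equal $e_1+O(t)$, and we redefine $A$ there by \eqref{mat}. By (S), this changes the matrix of $T'$ as little as we wish. Now $u'$ is a solution, and on the support of $\omega'$ in $B_j$ it equals $t\ell^{-sj}W_j$.

By \eqref{par}, $u'$ is nearly proportional to $K_A(\cdot,0)$ in $L^2(\omega')$. So the origin contributes at least $1-O(\epsilon)$ to $\Theta(u')$. The copies contribute at least $\Theta-O(\epsilon)$, by Steps 1--3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
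Start with $A=I$, $\sigma=0$, $\omega=\delta_{e_1}$ and $u=x_1$. Iterate Proposition \ref{step} with errors whose sum is less than $1$. For each $N$ we obtain a configuration with
$$
\fA\le1,\qquad\fS,\fS^*\le2,\qquad\|T\|^2\ge\Theta\ge N-1.
$$
Translate these configurations very far from each other, put $A=I$ between them, and add their measures. If the distances grow fast enough, three things hold. By (S), the operator on each configuration changes by at most $1$ in Hilbert--Schmidt norm. The interaction between different configurations has Hilbert--Schmidt norm at most $1$. Balls meeting several configurations contribute at most $1$ to $\fA$.

Thus $\fA$, $\fS$ and $\fS^*$ are finite, and so are $\fT\le\fS$ and $\fT^*\le\fS^*$. On the $N$-th configuration, $T_{a,b}$ coincides with $T$ for small $a$ and large $b$. Hence $\fN\ge\sqrt{N-1}-1$ for every $N$.
\end{proof}

\end{document}
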